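\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\mes}{\operatorname{mes}}

\begin{document}

\title[Finitely many gaps]{On the finiteness of the number of gaps in the spectrum\\ of multi-frequency Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the difference Schr\"odinger equation
$$
-\varphi(n-1)-\varphi(n+1)+V(T^nx)\varphi(n)=E\varphi(n),
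$$
where $T$ is any Diophantine shift or skew-shift of $\tor^d$, $d\ge2$. For one frequency and analytic $V$, a positive Lyapunov exponent forces a dense set of gaps. We prove that for $d\ge 2$ and typical $V$ the opposite is true: a compact interval on which the Lyapunov exponent is positive meets only finitely many gaps. No largeness of $V$ is assumed. Typical means prevalent, either among analytic potentials or in $C^r$, $r\ge2$. It follows that the spectrum is typically a Cantor set if and only if the Lyapunov exponent vanishes on it. We also show that the integrated density of states is typically H\"older continuous where the exponent is positive, and that at large coupling the spectrum is a single interval with probability close to one.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The purpose of this work is to determine the shape of the spectrum of
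\begin{equation}\label{eq:H}
[H(x)\varphi](n)=-\kappa\varphi(n-1)-\kappa\varphi(n+1)+V(T^nx)\varphi(n),\qquad x\in\tor^d,
\end{equation}
for $d\ge2$, in the regime of positive Lyapunov exponent. Here $0<\kappa\le1$. The usual normalization is $\kappa=1$, and small $\kappa$ amounts to large coupling. The map $T$ is either the shift $Tx=x+\omega$ with $\omega\in\tor^d$, or the skew-shift
$$
T(x_1,\dots,x_d)=(x_1+\omega,\,x_2+x_1,\,\dots,\,x_d+x_{d-1}),\qquad\omega\in\tor .
$$
In both cases we assume that for some $c,a>0$
\begin{equation}\label{eq:dioph}
\|k\cdot\omega\|\ge c|k|^{-a}
\end{equation}
for all nonzero $k$ in $\IZ^d$, respectively in $\IZ$. The spectrum $\Sigma$ of $H(x)$ does not depend on $x$. A \emph{gap} is a bounded component of $\IR\setminus\Sigma$. We write $L(E)$ for the Lyapunov exponent and $\cN$ for the integrated density of states, which we also regard as a measure.

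For $d=1$ the shape of the spectrum is understood. Sinai \cite{Sin} found, for large cosine-like potentials, that a resonance between an increasing and a decreasing eigenvalue graph opens a gap. Goldstein and Schlag \cite{GolSch2} showed that this mechanism needs only $L>0$. They proved that for analytic $V$ and almost every $\omega$ the spectrum is a Cantor set in that regime. Their theorem has recently been extended to a fixed Diophantine frequency by Han, Schlag and Yang \cite{HanSchYan}, and to all irrational frequencies by Ge, Jitomirskaya and You \cite{GeJitYou}.

For $d\ge2$ two eigenvalue graphs meet along a hypersurface. The energy of the resonance varies along it, so an energy which is lost at one phase may be recovered at another. Chulaevsky and Sinai \cite{ChuSin} accordingly conjectured that for two frequencies the spectrum can be an interval when the potential is large, smooth and generic. Goldstein, Schlag and Voda \cite{GolSchVod} proved this for large analytic potentials which satisfy certain nondegeneracy conditions; see \cite{Pia} on the genericity of those conditions. Earlier, Kr\"uger \cite{Kru} had found intervals in the spectrum of skew-shift operators at large coupling. The paper \cite{GolSchVod} also contains a finite volume criterion, valid whenever $L>0$, for the spectrum to contain a given small interval. Large coupling is used there to verify the criterion. To our knowledge the nonperturbative questions, which are the counterpart of \cite{GolSch2}, have remained open:
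\begin{enumerate}
\item[(a)] Does positivity of the Lyapunov exponent produce intervals in the spectrum?
\item[(b)] Can gaps accumulate at an energy where the exponent is positive?
\end{enumerate}

Some potentials must be excluded, since a potential which depends only on $x_1$ defines a one-frequency operator. We answer both questions for typical potentials, in the measure theoretic sense used in \cite{Avi}. Fix an \emph{arbitrary} real $V_0\in C^2(\tor^d)$ and set
\begin{equation}\label{eq:V}
V(x)=V_0(x)+\sum_{k\in\IZ^d}w_k\bigl(\xi_k\cos2\pi k\cdot x+\xi_k'\sin2\pi k\cdot x\bigr).
\end{equation}
Here $\xi_k,\xi_k'$ are independent standard Gaussian variables. The weights obey, for some $\eta,h>0$,
\begin{equation}\label{eq:w}
w_k\ge\eta e^{-h|k|},\qquad\sum_kw_k(1+|k|)^2<\infty .
\end{equation}
The main example is $V_0$ analytic and $w_k=\eta e^{-h|k|}$, with $\eta$ as small and $h$ as large as one wishes. Then $V$ is a small analytic perturbation of $V_0$.

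\begin{theorem}\label{th:main}
Let $d\ge2$, let $T$ satisfy \eqref{eq:dioph}, and fix $\kappa$. Let $V$ be given by \eqref{eq:V}, \eqref{eq:w}. With probability one, the following statements hold.
\begin{enumerate}
\item[(1)] $L$ is continuous, and the set $\{L=0\}$ has empty interior.
\item[(2)] Every compact interval $I$ on which $L>0$ meets only finitely many gaps. Thus $\Sigma\cap I$ is a finite union of intervals.
\item[(3)] On every such interval, $\cN$ is H\"older continuous with exponent $1/30$.
\end{enumerate}
\end{theorem}

Recall that $\Sigma$ has no isolated points and that $L>0$ off $\Sigma$. Hence (1) and (2) give the following reversal of the one-frequency picture.

\begin{cor}\label{cor:main}
With probability one, $\Sigma$ is a Cantor set if and only if $L$ vanishes on $\Sigma$. If $L>0$ on $\Sigma$, then $\Sigma$ is a finite union of nondegenerate intervals.
\end{cor}

Since $V_0$ is arbitrary, these properties are prevalent in the sense of \cite{HunSauYor}, and in particular dense. This is so in $C^r(\tor^d)$ for every $r\ge2$, and in the space of bounded real analytic functions on any given strip. In contrast, a Baire generic \emph{continuous} potential has Cantor spectrum \cite{AviBocDam}. Statement (3) should be compared with the modulus of continuity $\exp(-|\log t|^{c})$ obtained for analytic potentials in \cite{GolSch1} (shifts) and \cite{BouGolSch} (skew-shifts, large coupling). We have not tried to optimize the exponent.

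The same method applies to the question of Chulaevsky and Sinai for typical potentials of finite smoothness, and to its analogue for the skew-shift.

\begin{theorem}\label{th:large}
Let $T$ and $V$ be as in Theorem~\ref{th:main}. The probability that $\Sigma$ is a single interval tends to one as $\kappa\to0$.
\end{theorem}

These results do not decide the case of a given potential, or of trigonometric polynomials of a fixed degree. They also allow gaps to accumulate at zeros of $L$.

We now describe the proof of the main statement, part (2) of Theorem~\ref{th:main}. An orbit segment of length $N$ in $\tor^d$, $d\ge2$, admits interpolation by trigonometric polynomials of degree $N^{1-c}$. So even an analytic potential \eqref{eq:V} behaves along the segment like a sequence of independent variables, at the resolution $\exp(-N^\sigma)$ with some $\sigma<1$. This is much coarser than the accuracy $e^{-cN}$ which $L>0$ provides. Section~\ref{sec:elim} uses this to eliminate several kinds of degeneracy, for all phases and energies at once. Section~\ref{sec:green} deduces the decay of Green functions directly from the Thouless formula. No large deviation theorem is needed.

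Along a line segment in $\tor^d$ one sees the one-frequency picture of \cite{GolSch2}, in which resonances open pre-gaps at certain energies. The key fact is that two nearby parallel segments have no resonant energy in common. If an eigenvalue graph crosses the level $E$, we may therefore move to a segment on which the crossing survives at the next scale. By induction $E\in\Sigma$; this is Section~\ref{sec:segments}. Consequently, at a very small gap one graph must have an approximate maximum and another an approximate minimum, at almost the same height. That is one of the eliminated degeneracies, as we show in Section~\ref{sec:gaps}. The theorems are proved in Section~\ref{sec:proofs}.

Several of these ideas have predecessors. Eliminating resonances by varying the potential is due to Chan \cite{Cha} and Chulaevsky \cite{Chu}. Gaussian potentials on the torus, and lower bounds for their interpolation error, were used by Chulaevsky and Sodin \cite{ChuSod} to prove localization at large coupling. Our crossings are modeled on the regular segments of \cite{GolSch2}, and the separation of eigenvalues in Section~\ref{sec:gaps} follows an argument of that paper. Following one energy through all scales by moving the phase is the scheme of \cite{Kru} and \cite{GolSchVod}.

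\section{The basic tools}\label{sec:tools}

\noindent{\em (a) The dynamics}

\smallskip
The map $T$ is affine, minimal and uniquely ergodic, and it preserves Lebesgue measure. For $n\ne0$,
\begin{equation}\label{eq:dyn}
\|DT^n\|\le C|n|^d,\qquad\dist(T^nx,x)\ge c|n|^{-a}.
\end{equation}
By \eqref{eq:dioph}, Weyl's inequality and the Erd\H os--Tur\'an--Koksma inequality, orbit segments of length $N$ have discrepancy $O(N^{-c})$ uniformly in $x$; see \cite{KuiNie}, \cite{Mon}. Hence there is $0<\beta<1/d$ such that
\begin{equation}\label{eq:count}
\#\{|n|\le N:\dist(T^nx,y)<N^{-\beta}\}\le CN^{1-d\beta}\qquad\text{for all }x,y.
\end{equation}
We set
$$
\sigma=1-\beta/4\in(\tfrac12,1),\qquad\eps_s=\eps_s(N)=\exp(-N^s).
$$
We shall constantly use that $N^C\eps_t\,\eps_s^{-C}\to0$ as $N\to\infty$, for any $C$ and any $0<s<t$.

A \emph{box} is a finite interval in $\IZ$. A pair $(x_1,x_2)$ is \emph{$\rho$-separated} on a box $\Lambda$ if $\dist(T^mx_1,T^nx_2)\ge\rho$ for all $m,n\in\Lambda$. By \eqref{eq:dyn}, for large $N$,
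\begin{equation}\label{eq:sep}
\text{if }\ \rho=\dist(x_1,x_2)\le2\eps_{1/4},\ \text{ then $(x_1,x_2)$ is $N^{-C}\rho$-separated on $[-N,N]$.}
\end{equation}

\medskip
\noindent{\em (b) Operators in finite volume}

\smallskip
For $\Lambda\subset\IZ$ let $H_\Lambda(x)$ be the restriction of $H(x)$ to $\Lambda$ with zero boundary conditions. For finite $\Lambda$ put $f_\Lambda=\det(H_\Lambda(x)-E)$ and $G_\Lambda=(H_\Lambda(x)-E)^{-1}$. Let $\nu_\Lambda(x,E,\eps)$ be the number of eigenvalues of $H_\Lambda(x)$ in $[E-\eps,E+\eps]$, counted with multiplicity. If $\Lambda=[n_1,n_2]$ and $m\le n$, Cramer's rule gives
\begin{equation}\label{eq:cramer}
|G_\Lambda(m,n)|=\kappa^{n-m}\,|f_{[n_1,m-1]}|\,|f_{[n+1,n_2]}|\,/\,|f_\Lambda| .
\end{equation}

The eigenvalues of a box $\Lambda$ are simple. Listed in increasing order, they are $C^2$ functions of $x\in\tor^d$, which we call the \emph{branches} of $\Lambda$. Let $\lambda$ be a branch, and let $\psi$ be its normalized eigenvector at $x$, extended by zero. The \emph{defect} of $\lambda$ at $x$ is $\|(H(x)-\lambda(x))\psi\|$. It is at most the sum of $|\psi|$ at the two ends of $\Lambda$, and it is an upper bound for $\dist(\lambda(x),\Sigma)$.

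Suppose that $\|V\|_{C^2}\le N$ and $\Lambda\subset[-N,N]$. Then the first two derivatives of $x\mapsto H_\Lambda(x)$ have norm at most $N^C$. So all eigenvalues are $N^C$-Lipschitz. If $\lambda(x)$ is at distance at least $\eps\le1$ from the other eigenvalues, second order perturbation theory gives
\begin{equation}\label{eq:hess}
\|D^2\lambda(x)\|\le N^C/\eps .
\end{equation}

We need three standard facts; see \cite{DamFil}, \cite{Joh}. First, by unique ergodicity, the normalized eigenvalue counting measure of $H_{[1,n]}(x)$ converges weakly to $\cN$, uniformly in $x$. Second, the Thouless formula reads
$$
L(E)+\log\kappa=\int\log|E-E'|\,d\cN(E').
$$
Third, for each $E\in\Sigma$ there are $x$ and $\psi$ such that
\begin{equation}\label{eq:bdd}
H(x)\psi=E\psi,\qquad\psi(0)=1=\sup_n|\psi(n)| .
\end{equation}

\medskip
\noindent{\em (c) The generalized Minami estimate}

\smallskip
The case $p=2$ of the next lemma goes back to \cite{Min}. For general $p$ see \cite{GraVag}, \cite{BelHisSto}, \cite{ComGerKle}.

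\begin{lemma}\label{lem:minami}
Let $A$ be a Hermitian $M\times M$ matrix, let $g_1,\dots,g_M$ be independent standard Gaussian variables, and let $\delta>0$. The probability that $A+\delta\operatorname{diag}(g_1,\dots,g_M)$ has at least $p$ eigenvalues in a given interval of length $\eps$ is at most $(CM\eps/\delta)^p$. The constant $C$ is absolute.
\end{lemma}

\section{Eliminating resonances via interpolation}\label{sec:elim}

In this section, constants and the meaning of ``$N$ large'' depend only on $T$, on the weights and on the exponents involved. They do not depend on $\kappa$. The \emph{jet} of a function at a point is the pair formed by its value and its gradient.

\begin{lemma}\label{lem:interp}
Let $N$ be large, let $\Lambda\subset[-N,N]$ be a box, and let $(x_1,x_2)$ be $\rho$-separated on $\Lambda$, $0<\rho\le1$. The jets of $V$ at the points $T^nx_i$, $n\in\Lambda$, $i=1,2$, form a Gaussian vector whose covariance matrix is at least $\delta^2$ times the identity, where $\delta=\rho^3\eps_\sigma$. For a single orbit the same holds with $\delta=\eps_\sigma$.
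\end{lemma}

\begin{proof}
Put $R=N^{-\beta}$, $K=\lceil N^{1-\beta/2}\rceil$ and $S(x)=\sum_{j}\sin^2\pi x^{(j)}$, where $x^{(j)}$ are the coordinates of $x$. Note that $4\dist(x,0)^2\le S(x)\le d$. With $\mathcal C_K$ the Chebyshev polynomial of degree $K$, set
$$
U(x)=\mathcal C_K\bigl(1+2(R^2-S(x))/d\bigr)\big/\,\mathcal C_K\bigl(1+2R^2/d\bigr).
$$
This trigonometric polynomial has degree at most $K$ in each variable, and $|U|\le U(0)=1$. Moreover $|U(x)|+|\nabla U(x)|\le CK^2e^{-cKR}$ when $\dist(x,0)\ge R$. If $Q(y)=1$ and $(u,v)\in\IR\times\IR^d$, then
\begin{equation}\label{eq:jet}
Q(x)\Bigl(u+\frac1{2\pi}\sum_{j=1}^d\bigl(v_j-u\,\partial_jQ(y)\bigr)\sin2\pi(x^{(j)}-y^{(j)})\Bigr)
\end{equation}
has jet $(u,v)$ at $y$. Its jet vanishes wherever the jet of $Q$ does.

By \eqref{eq:dyn}, the points of an orbit segment $\{T^nx:|n|\le N\}$ are at least $b_N=c(2N)^{-a}$ apart. Call a set $X$ \emph{tame} if its points are at least $b_N/2$ apart and all but at most one of them lie on one such segment. For a tame set $X$ and $y\in X$, let
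$$
Q(x)=U(x-y)\prod_{z\in X,\ 0<\dist(z,y)<R}\frac{S(x-z)}{S(y-z)} .
$$
By \eqref{eq:count} and $d\ge2$, the product has at most $p=CN^{1-2\beta}$ factors. The jet of $Q$ vanishes at the points $z$ which occur in the product. At the remaining points of $X\setminus\{y\}$, the jet of \eqref{eq:jet} is at most
$$
N^{Cp}e^{-cKR}(|u|+|v|)\le N^{-2}(|u|+|v|),
$$
because $KR\ge N^{1-3\beta/2}$. Summing \eqref{eq:jet} over $y\in X$, we obtain a linear map from data on $X$ to polynomials. Its composition with taking jets on $X$ is within $1/2$ of the identity, and so is invertible. Thus any data of norm at most one on a tame set are interpolated exactly by a real trigonometric polynomial of degree at most $2K$ in each variable, bounded by $N^{Cp}\le e^K$.

Now let $X_i=\{T^nx_i:n\in\Lambda\}$, and let $y\in X_1$, say. At most one point $z\in X_2$ has $\dist(z,y)<b_N/2$. The sets $X_1$ and $(X_2\setminus\{z\})\cup\{y\}$ are tame. On each of them interpolate the jet $(1,0)$ at $y$ and zero jets elsewhere. Let $Q$ be the product of these two polynomials and, if $z$ exists, of $S(x-z)/S(y-z)$. Then $Q(y)=1$, $|\nabla Q(y)|\le C/\rho$ and $|Q|\le C\rho^{-2}e^{2K}$. The jet of $Q$ vanishes at all other points of $X_1\cup X_2$. Using \eqref{eq:jet} again, we interpolate any unit vector $\zeta$ of data on $X_1\cup X_2$ by a polynomial $P$ of degree at most $5K$ in each variable, with $|P|\le\rho^{-3}e^{3K}$.

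Write $P=\sum_kw_k(a_k\cos2\pi k\cdot x+a_k'\sin2\pi k\cdot x)$. By Parseval's identity and \eqref{eq:w} we can do this with $\sum_k(a_k^2+a_k'^2)\le\rho^{-6}e^{CK}$. Let $\mathcal J$ denote the vector of jets on $X_1\cup X_2$. The Cauchy--Schwarz inequality yields
$$
1=\langle\zeta,\mathcal JP\rangle^2\le\rho^{-6}e^{CK}\operatorname{Var}\langle\zeta,\mathcal JV\rangle .
$$
Since $CK\le2N^\sigma$ for large $N$, the claim follows. A single orbit is tame, and the same argument applies to it without the factors of $\rho$.
\end{proof}

Thus the vector of jets has the law of $\delta g+Z$, where $g$ is a standard Gaussian vector and $Z$ is independent of $g$. Condition on $Z$ and apply Lemma~\ref{lem:minami}. For subsets $\Lambda_1,\Lambda_2\subset\Lambda$ and any $E$, $\eps$, $p$ we obtain
\begin{equation}\label{eq:minami}
\IP\bigl\{\nu_{\Lambda_1}(x_1,E,\eps)+\nu_{\Lambda_2}(x_2,E,\eps)\ge p\bigr\}\le(N^C\eps/\delta)^p .
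\end{equation}
The same bound holds for one orbit. Take $p=2$ and let $E$ run over an $\eps$-net. For $\eps\le1$ this gives
\begin{equation}\label{eq:close}
\IP\bigl\{H_\Lambda(x_1),\,H_\Lambda(x_2)\text{ have eigenvalues in $[-2N,2N]$ at distance}\le\eps\bigr\}\le N^C\eps/\delta^2 .
\end{equation}

Let $\cF_N$ be the family of subsets of $[-N,N]$ which are unions of at most $d+2$ boxes. It has at most $N^C$ members. For $\sigma<s<1$ put $M=\lfloor1/\eps_s\rfloor$. An \emph{$s$-segment} is a straight segment in $\tor^d$, of length at most $\eps_{1/4}$, which joins two distinct points of the grid $M^{-1}\IZ^d$. There are at most $\eps_s^{-2d}$ of them. Since $d\ge2$, for each $s$-segment $\Gamma$ we can fix a coordinate vector $e$ which makes an angle of at least $\pi/4$ with the line of $\Gamma$. Then $\Gamma^*=\Gamma+e/M$ is an $s$-segment at distance at least $\eps_s/2$ from $\Gamma$.

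\begin{prop}\label{prop:generic}
Fix $\sigma<s<t<1$ and let $N$ be large. Outside an event of probability at most $\eps_\sigma$, either $\|V\|_{C^2}>N$ or the following statements hold.
\begin{enumerate}
\item[(G1)] $\nu_\Lambda(x,E,\eps_s)\le d+1$ for all $x$, all $E$ and all $\Lambda\in\cF_N$.
\item[(G2)] On any piece of length $\eps_s$ of an $s$-segment, every branch of every box in $[-N,N]$ has oscillation greater than $2\eps_t$.
\item[(G3)] Let $\Gamma$ be an $s$-segment and $E\in\IR$. At least one of $\Gamma$, $\Gamma^*$ has the property that $\nu_\Lambda(x,E,\eps_t)\le1$ for all its points $x$ and all $\Lambda\in\cF_N$.
\item[(G4)] Let $(x_1,x_2)$ be $\eps_s$-separated on a box $\Lambda\subset[-N,N]$. Let $\lambda_1,\lambda_2$ be branches of $\Lambda$ such that $\lambda_i(x_i)$ is at distance at least $\eps_s$ from the other eigenvalues of $H_\Lambda(x_i)$. Then
$$
|\lambda_1(x_1)-\lambda_2(x_2)|+|\nabla\lambda_1(x_1)|+|\nabla\lambda_2(x_2)|>\eps_t .
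$$
\item[(G5)] $\mes\{x:\nu_{[-N,N]}(x,E,\eps_s)\ge1\}\le\eps_s^{1/15}$ for all $E$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume $\|V\|_{C^2}\le N$. Then all eigenvalues lie in $[-2N+1,2N-1]$ and are $N^C$-Lipschitz in $x$. We bound the probability that each statement fails.

(G1). Take a net of mesh $N^{-C}\eps_s$ in $\tor^d\times[-2N,2N]$. If (G1) fails, then $\nu_\Lambda(x,E,2\eps_s)\ge d+2$ at a point of the net. By \eqref{eq:minami} for one orbit, this has probability at most
$$
N^C\eps_s^{-d-1}(\eps_s/\eps_\sigma)^{d+2}=N^C\eps_s\,\eps_\sigma^{-d-2}.
$$

(G2). Mark points at spacing $\eps_s/2$ on each $s$-segment. If (G2) fails, the spectra of some box at two consecutive marked points are within $2\eps_t$ of each other. By \eqref{eq:sep} we may use \eqref{eq:close} with $\delta=\eps_s^4$. The probability is at most $N^C\eps_t\,\eps_s^{-C}$.

(G3). Take a net of mesh $N^{-C}\eps_t$ in the three-dimensional set $\Gamma\times\Gamma^*\times[-2N,2N]$. If (G3) fails, then for some $\Gamma$, some $\Lambda_1,\Lambda_2\in\cF_N$ and some point $(x_1,x_2,E)$ of the net,
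$$
\nu_{\Lambda_1}(x_1,E,2\eps_t)+\nu_{\Lambda_2}(x_2,E,2\eps_t)\ge4 .
$$
Again we may take $\delta=\eps_s^4$, by \eqref{eq:sep}. By \eqref{eq:minami} the probability is at most
$$
N^C\eps_s^{-2d}\,\eps_t^{-3}\,(\eps_t/\eps_s^4)^4\le N^C\eps_t\,\eps_s^{-C}.
$$

(G4). Take a net of mesh $\eps_t\eps_s^2$ in $\tor^d\times\tor^d$. Suppose that (G4) fails. By \eqref{eq:hess}, some point $(x_1,x_2)$ of the net is $\eps_s/2$-separated on $\Lambda$ and makes the sum in (G4) at most $2\eps_t$. Fix the net point, the box and the indices of the two branches. Write the jets as $\delta g+Z$ with $\delta=\eps_s^4$. Condition on $Z$ and on the components of $g$ which belong to the values of $V$. This determines the eigenvalues and their normalized eigenvectors $\psi_1,\psi_2$. We have
$$
\nabla\lambda_i(x_i)=\sum_{n\in\Lambda}\psi_i(n)^2\,(DT^n)^{\mathsf T}\,\nabla V(T^nx_i),\qquad\max_n\psi_i(n)^2\ge\frac1{2N+1}.
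$$
So the two gradients are conditionally independent Gaussian vectors. By \eqref{eq:dyn}, each has covariance at least $N^{-C}\delta^2$. The conditional probability that both have norm at most $2\eps_t$ is therefore at most $N^C(\eps_t/\delta)^{2d}$. Together with \eqref{eq:close}, this bounds the total probability by
$$
N^C(\eps_t\eps_s^2)^{-2d}\,(\eps_t/\delta^2)\,(\eps_t/\delta)^{2d}\le N^C\eps_t\,\eps_s^{-C}.
$$

(G5). Let $\rho=\eps_s^{1/12}$. The pairs $(x_1,x_2)$ which are not $\rho$-separated on $[-N,N]$ have measure at most $N^C\rho^d\le N^C\eps_s^{1/6}$. For each of the other pairs, the two spectra of $[-N,N]$ come within $2\eps_s$ with probability at most $N^C\eps_s^{1/2}\eps_\sigma^{-2}$, by \eqref{eq:close}. By Fubini's theorem and Markov's inequality, outside an event of probability $\eps_s^{1/7}$ the separated pairs for which this happens have measure at most $\eps_s^{1/3}$. The square of the measure in (G5) is then at most $N^C\eps_s^{1/6}\le\eps_s^{2/15}$.

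The five probabilities add up to less than $\eps_\sigma$ for large $N$.
\end{proof}

We shall use Proposition~\ref{prop:generic} for finitely many pairs $(s,t)$, which depend only on $\sigma$ and $d$. By the Borel--Cantelli lemma there is an almost surely finite $N_0=N_0(V,\kappa)$ such that $\|V\|_{C^2}\le N_0$, and (G1)--(G5) hold for all these pairs and all $N\ge N_0$. Moreover,
\begin{equation}\label{eq:tight}
\lim_{n\to\infty}\ \sup_{0<\kappa\le1}\IP\{N_0>n\}=0 .
\end{equation}
The next three sections are deterministic. In them we fix a potential with $N_0<\infty$.

\section{Green functions in finite volume}\label{sec:green}

\begin{defi}
We say that condition $(D)$ holds on a compact interval $I$, with constants $\gamma>0$ and $n_0$, if
$$
|G_\Lambda(m,n)|\le e^{-\gamma|\Lambda|}\max\bigl(1,\dist(E,\spec H_\Lambda(x))^{-d-1}\bigr)
$$
for all $x$, all $E$ with $\dist(E,I)\le\gamma$, all boxes with $|\Lambda|\ge n_0$, and all $m,n\in\Lambda$ with $|m-n|\ge|\Lambda|/4$.
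\end{defi}

\begin{lemma}\label{lem:green}
The function $L$ is continuous, and $(D)$ holds on every compact interval on which $L>0$. If $\kappa\le\kappa_0(N_0)$, then $(D)$ holds on $[-N_0-2,N_0+2]\supset\Sigma$ with $\gamma=1$ and $n_0=N_0$.
\end{lemma}

\begin{proof}
Fix $s\in(\sigma,1)$ and a box $\Lambda$ of length $n\ge N_0$. Write $\nu(y)=\nu_\Lambda(x,E,y)$ and $\Delta=\dist(E,\spec H_\Lambda(x))$. For $N_0\le\ell\le n$, cut $\Lambda$ into at most $2n/\ell$ boxes of length at most $\ell$. Each cut is a perturbation of rank two. Hence (G1) at scale $\ell$ gives $\nu(e^{-\ell^s})\le Cn/\ell$. Thus
$$
\nu(y)\le Cn\,(\log1/y)^{-1/s}\quad\text{for }e^{-n^s}\le y\le e^{-N_0^s},\qquad\nu(y)\le d+1\quad\text{for }y\le e^{-n^s}.
$$
Let $E_j$ be the eigenvalues of $H_\Lambda(x)$. For $0<\tau\le e^{-N_0^s}$ we conclude that
\begin{equation}\label{eq:trunc}
\begin{aligned}
0&\le\sum_j\log\max(|E_j-E|,\tau)-\log|f_\Lambda|=\int_0^\tau\nu(y)\,\frac{dy}y\\
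&\le Cn\,(\log1/\tau)^{1-1/s}+(d+1)\log^+(1/\Delta).
\end{aligned}
\end{equation}
Letting $n\to\infty$ in the bound on $\nu$ gives $\cN((E-y,E+y))\le C(\log1/y)^{-1/s}$ for small $y$. By the Thouless formula, the continuous functions $\int\log\max(|E'-E|,\tau)\,d\cN(E')$ therefore converge uniformly to $L(E)+\log\kappa$ as $\tau\to0$. So $L$ is continuous.

Now use the uniform convergence of the counting measures in \eqref{eq:trunc}, with $\tau$ fixed, and then let $\tau\to0$. Uniformly in $x$ and in bounded $E$, we get
$$
-o(n)-(d+1)\log^+(1/\Delta)\le\log|f_\Lambda|-n\bigl(L(E)+\log\kappa\bigr)\le o(n).
$$
By \eqref{eq:cramer}, it follows that $|G_\Lambda(m,m')|\le e^{-L(E)|m-m'|+o(n)}\max(1,\Delta^{-d-1})$. This proves $(D)$ where $L>0$.

For the last claim take $\tau=e^{-N_0^s}$ in \eqref{eq:trunc}. Then $|f_\Lambda|\ge C^{-n}\min(1,\Delta^{d+1})$, with $C$ depending on $N_0$ but not on $\kappa$. The product of the two determinants in the numerator of \eqref{eq:cramer} is at most $C^n$. For small $\kappa$ the factor $\kappa^{|m-m'|}\le\kappa^{n/4}$ gives the required decay.
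\end{proof}

From here to the end of Section~\ref{sec:gaps} we assume that $(D)$ holds on $I$. Constants and the meaning of ``$N$ large'' may now depend also on $N_0$, $\gamma$ and $n_0$. They have no other dependence on $V$ or $\kappa$.

\begin{lemma}\label{lem:decay}
Let $\sigma<s<r<1$, let $N$ be large, and let $\ell\ge N^r$ be an integer. Let $\Lambda$ be a box or $\IZ$. Suppose that $H_\Lambda(x)\psi=E\psi$, where $|\psi|\le1$ and $\dist(E,I)\le\gamma$. Let $n\in\Lambda$ and $\Lambda'=\Lambda\cap[n-\ell,n+\ell]$. If $\dist(E,\spec H_{\Lambda'}(x))\ge\eps_s/4$, then $|\psi(n)|\le e^{-\gamma\ell/2}$.
\end{lemma}

\begin{proof}
Express $\psi(n)$ through $G_{\Lambda'}$ and the values of $\psi$ at the neighbors of $\Lambda'$ in $\Lambda$. Only the entries $G_{\Lambda'}(n,n\pm\ell)$ can occur. If one does, then $\ell<|\Lambda'|\le2\ell+1$. Hence $|\psi(n)|\le2e^{-\gamma\ell}(4/\eps_s)^{d+1}$, which is at most $e^{-\gamma\ell/2}$.
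\end{proof}

\section{Segments of eigenvalue graphs and their persistence}\label{sec:segments}

Fix exponents $\sigma<u<v<1$.

\begin{defi}\label{def:crossing}
A \emph{crossing of $E$ at scale $N$} consists of a box $\Lambda\subset[-N,N]$, a branch $\lambda$ of $\Lambda$, and a straight segment $\Gamma\subset\tor^d$ of length at most $\eps_\sigma$, such that
\begin{enumerate}
\item[(i)] $\min_\Gamma\lambda\le E-\eps_u$ and $\max_\Gamma\lambda\ge E+\eps_u$,
\item[(ii)] the defect of $\lambda$ is at most $\eps_v$ on the $\eps_u^2$-neighborhood of $\Gamma$.
\end{enumerate}
\end{defi}

A crossing shows at once that $\dist(E,\Sigma)\le\eps_v$. For $d=1$ one cannot conclude that $E\in\Sigma$, since a later resonance may open a gap at $E$. For $d\ge2$ one can.

\begin{prop}\label{prop:persist}
If $E\in I$ has a crossing at a sufficiently large scale $N$, then $E\in\Sigma$.
\end{prop}

\begin{proof}
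Let $\theta=v/u\in(1,2)$ and $N'=\lfloor N^\theta\rfloor$. We construct a crossing of $E$ at scale $N'$. Iteration then gives $\dist(E,\Sigma)=0$.

Fix $s,t$ with $\max(\sigma,u/\theta)<s<t<u$. A prime on $\eps$ will refer to the scale $N'$, and we put $\eps=\eps'_t$. Since $u<\theta s<\theta t<v$, each term of the sequence
$$
\eps_u,\quad\eps'_s,\quad\eps,\quad\eps_v
$$
is smaller than any fixed power of the preceding one, for large $N$.

Move the endpoints of $\Gamma$ to nearest points of the grid of exponent $s$ at scale $N'$. They stay distinct, because $\Gamma$ has length at least $N^{-C}\eps_u$. The resulting segment $\Gamma_0$ has length at most $2\eps_\sigma\le\eps'_{1/4}$. So it is an $s$-segment at scale $N'$. Both $\Gamma_0$ and $\Gamma_0^*$ are within Hausdorff distance $C\eps_s'$ of $\Gamma$. Hence on each of them $\lambda$ has defect at most $\eps_v$ and takes both values $E\pm\eps_u/2$. By (G3) at scale $N'$, on one of the two segments we have
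\begin{equation}\label{eq:single}
\nu_{\Lambda''}(x,E,\eps)\le1\qquad\text{for all }\Lambda''\in\cF_{N'} .
\end{equation}
Choose a piece $\Gamma'$ of that segment on which $|\lambda-E|\le\eps/8$, and at whose endpoints $\lambda$ equals $E-\eps/8$ and $E+\eps/8$. By (G2) at scale $N'$, the length of $\Gamma'$ is less than $\eps'_s\le\eps'_\sigma$.

Let $\Lambda'=[-N',N']$ and $x\in\Gamma'$. By the bound on the defect, $H_{\Lambda'}(x)$ has an eigenvalue $\lambda'(x)$ within $\eps_v$ of $\lambda(x)$. Thus $|\lambda'(x)-E|\le\eps/4$. By \eqref{eq:single} it has no other eigenvalue in $[E-\eps,E+\eps]$. Since $\Gamma'$ is connected, $\lambda'$ is the restriction of a single branch of $\Lambda'$. This branch satisfies (i) at scale $N'$, because $\eps/8-\eps_v\ge\eps'_u$.

It remains to check (ii). Let $\Lambda_+=[N+2,N']$ and $\Lambda_-=[-N',-N-2]$. The restriction of $H(x)$ to $\Lambda_-\cup\Lambda\cup\Lambda_+\in\cF_{N'}$ is the direct sum of three operators. For $x\in\Gamma'$ the middle one has the eigenvalue $\lambda(x)$. So \eqref{eq:single} shows that $H_{\Lambda_\pm}(x)$ have no eigenvalue in $[E-\eps,E+\eps]$. When $x$ moves by at most $(\eps'_u)^2$, all eigenvalues move by less than $\eps/8$. Therefore
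$$
\dist\bigl(\lambda'(x),\spec H_{\Lambda_\pm}(x)\bigr)\ge\eps/2
$$
on the $(\eps'_u)^2$-neighborhood of $\Gamma'$. Apply Lemma~\ref{lem:decay} at scale $N'$ to the eigenvector of $\lambda'(x)$, with $n=\pm N'$ and $\ell=N'-N-2$. The defect of $\lambda'$ is at most $2e^{-\gamma\ell/2}\le\eps'_v$. Thus $(\Lambda',\lambda',\Gamma')$ is a crossing of $E$ at scale $N'$.
\end{proof}

\section{Resonances and the absence of small gaps}\label{sec:gaps}

\begin{prop}\label{prop:gaps}
There are $g_0>0$ and $A=A(\sigma,d)$ such that every gap contained in $I$ has length greater than
$$
\min\Bigl(g_0,\ \exp\bigl(-(\log(2/\kappa))^A\bigr)\Bigr).
$$
The constant $g_0$ depends on $V$ and $\kappa$ only through $N_0$, $\gamma$ and $n_0$.
\end{prop}

\begin{proof}
Suppose that $(E_-,E_+)\subset I$ is a gap whose length $g$ does not exceed this bound. Let $E$ be its midpoint. Put $J=(2d+2)^2$ and fix exponents
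$$
\sigma<s<s_1<s_2<r_0<r_1<\dots<r_J<p<1 .
$$
Let $N=\lfloor(\log1/g)^{1/p}\rfloor$, so that $\exp(-(N+1)^p)\le g\le\eps_p$. This scale is large if $g_0$ is small. We write $B(x,\rho)$ for the ball of radius $\rho$ about $x$.

\smallskip
{\em Step 1: branches which leave the edges of the gap.} We treat $E_-$; the edge $E_+$ is treated in the same way. Let $x_-$ and $\psi$ be given by \eqref{eq:bdd} for the energy $E_-$. Call a box $\Lambda\subset[-N,N]$ \emph{resonant} if $\nu_\Lambda(x_-,E,\eps_s)\ge1$. Choose a resonant box whose right endpoint $n_1$ is smallest. Among the resonant boxes in $[n_1+2,N]$ choose one whose right endpoint $n_2$ is smallest, and so on. On the union of the chosen boxes the operator is a direct sum. So by (G1) the process stops after at most $d+1$ steps. Let $P_-$ be the set of all $n_i$ and $n_i+1$. It has at most $2d+2$ elements, and it meets every resonant box. Consequently, for every box $\Lambda'\subset[-N,N]\setminus P_-$,
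\begin{equation}\label{eq:nonres}
\dist(E',\spec H_{\Lambda'}(x))\ge\eps_s/4\qquad\text{if }x\in B(x_-,2\eps_s^2),\ |E'-E|\le\eps_s/2 .
\end{equation}

Choose an integer $n\in[N/4,N/2]$ such that $n$ and $-n$ are at distance at least $N/(100d)$ from $P_-$. Set $\Lambda=[-n,n]$. By \eqref{eq:nonres} and Lemma~\ref{lem:decay}, we have $|\psi(\pm(n+1))|\le e^{-cN}$. Since $\psi(0)=1$, some branch $\lambda$ of $\Lambda$ satisfies $|\lambda(x_-)-E_-|\le2e^{-cN}$.

On $B(x_-,\eps_s^2)$ we have $|\lambda-E|\le\eps_s/2$. So \eqref{eq:nonres} and Lemma~\ref{lem:decay} show that the defect of $\lambda$ on this ball is at most $2e^{-cN}<g/2$. Thus $\lambda$ omits the value $E$ there, and by continuity $\lambda<E$ on the whole ball. The ball contains an $s_1$-segment, so by (G2) the oscillation of $\lambda$ on it exceeds $2\eps_{s_2}$. We conclude that
\begin{equation}\label{eq:range}
\text{$\lambda$ takes every value in $[E-2\eps_{s_2},E-g]$ on $B(x_-,\eps_s^2)$.}
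\end{equation}
For $E_+$ we obtain a point $x_+$, a set $P_+$, and a branch which takes every value in $[E+g,E+2\eps_{s_2}]$.

\smallskip
{\em Step 2: passage to a smaller box.} Fewer than $J$ distances occur between two points of $P_-$ or between two points of $P_+$. Hence for some $i<J$ none of them lies in $(N^r,N^{r'}]$, where $r=r_i$ and $r'=r_{i+1}$. Take exponents
$$
r<q<q_1<q_2<u<v<r',
$$
fixed in advance for each $i$. Set
$$
\ell=\lceil N^r\rceil,\qquad b=\lfloor N^{r'}/10\rfloor,\qquad m=\eps_u,\qquad\Lambda_0=[-b,b].
$$
By \eqref{eq:range} there is $y\in B(x_-,\eps_s^2)$ with $\lambda(y)=E-3m$. Let $\varphi$ be the normalized eigenvector at $y$. Let $n_-$ be a point where $|\varphi|$ is maximal, so that $|\varphi(n_-)|\ge1/N$. By \eqref{eq:nonres} and Lemma~\ref{lem:decay}, $n_-$ is within distance $\ell$ of $P_-$. By the choice of $i$, no point $j\in P_-$ has $2\ell<|j-n_-|\le5b$. By the choice of $n$, the box $[n_--5b,n_-+5b]$ lies in $\Lambda$.

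Put $y_-=T^{n_-}y$ and $B_-=B(y_-,\eps_q^2)$. Then $T^{-n_-}B_-\subset B(x_-,2\eps_s^2)$. So \eqref{eq:nonres} gives, for every box $\Lambda'\subset\{j:2\ell<|j|\le5b\}$,
\begin{equation}\label{eq:annulus}
\dist(E',\spec H_{\Lambda'}(x))\ge\eps_s/4\qquad\text{if }x\in B_-,\ |E'-E|\le\eps_s/2 .
\end{equation}
By Lemma~\ref{lem:decay}, $|\varphi(n_-\pm(b+1))|\le e^{-cb}$. Restricting $\varphi(n_-+\cdot)$ to $\Lambda_0$, we find a branch $\lambda_-$ of $\Lambda_0$ with
$$
|\lambda_-(y_-)-(E-3m)|\le2Ne^{-cb}\le m/2 .
$$
On $B_-$ we have $|\lambda_--E|\le\eps_q/2$. By \eqref{eq:annulus} and Lemma~\ref{lem:decay}, the defect of $\lambda_-$ on $B_-$ is at most $2e^{-cb}\le\eps_v$. In the same way we obtain $y_+$, $B_+$ and a branch $\lambda_+$ of $\Lambda_0$. They have the same properties, except that $|\lambda_+(y_+)-(E+3m)|\le m/2$.

\smallskip
{\em Step 3: separation of the eigenvalues.} We claim that
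\begin{equation}\label{eq:simple}
\nu_{[-b',b']}(x,E,\eps_q)\le1\qquad\text{for }x\in B_-\cup B_+,\quad b\le b'\le4b .
\end{equation}
Suppose instead that $\psi_1,\psi_2$ are real orthonormal eigenvectors, with eigenvalues $E_1,E_2\in[E-\eps_q,E+\eps_q]$. By \eqref{eq:annulus} and Lemma~\ref{lem:decay}, both are at most $e^{-\gamma\ell/2}$ in modulus outside $[-4\ell,4\ell]$. So $|\psi_1(j_0)|\ge1/N$ for some $|j_0|\le4\ell$. Let $\chi=\psi_2-\alpha\psi_1$ with $\alpha=\psi_2(j_0)/\psi_1(j_0)$. Then $|\alpha|\le N$, $\chi(j_0)=0$ and $\|\chi\|\ge1$. Green's formula gives
$$
\kappa\,\bigl|\psi_1(j_0)\psi_2(j_0+1)-\psi_1(j_0+1)\psi_2(j_0)\bigr|=|E_1-E_2|\,\Bigl|\sum_{j\le j_0}\psi_1(j)\psi_2(j)\Bigr|\le2\eps_q .
$$
Hence $|\chi(j_0+1)|\le2N\eps_q/\kappa$. Moreover, $\chi$ solves the eigenvalue equation at energy $E_2$ up to an error of at most $2N\eps_q$ at each site. Solving the recursion from $j_0$, we get
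$$
|\chi(j)|\le(C/\kappa)^{9\ell}N\eps_q\qquad\text{for }|j|\le4\ell .
$$
The bound on $g$ gives $\log(2/\kappa)\le(N+1)^{1/A}$. Choose $A$ so that $1/A<q-r$ for every $i$. Then the right-hand side above is at most $\eps_q^{1/2}$. Outside $[-4\ell,4\ell]$ we have $|\chi|\le2Ne^{-\gamma\ell/2}$. This contradicts $\|\chi\|\ge1$, and \eqref{eq:simple} follows.

\smallskip
{\em Step 4: two almost equal critical values.} Suppose that $\lambda_-(z)\ge E+m$ for some $z\in B(y_-,\eps_q^2/2)$. Then $\Lambda_0$, $\lambda_-$ and the segment from $y_-$ to $z$ form a crossing of $E$ at scale $N$. Proposition~\ref{prop:persist} would give $E\in\Sigma$, which is false. Arguing in the same way for $\lambda_+$, we see that
\begin{equation}\label{eq:onesided}
\lambda_-<E+m\ \text{ on }B(y_-,\eps_q^2/2),\qquad\lambda_+>E-m\ \text{ on }B(y_+,\eps_q^2/2).
\end{equation}
By \eqref{eq:simple}, on $B_\pm$ the branch $\lambda_\pm$ is at distance at least $\eps_q/2$ from the other eigenvalues. So $\|D^2\lambda_\pm\|\le\eps_q^{-2}$ there, by \eqref{eq:hess}. Move from $y_-$ by the distance $\sqrt m$ in the direction of $\nabla\lambda_-(y_-)$. By \eqref{eq:onesided}, $\lambda_-$ increases by at most $5m$. Likewise $\lambda_+$ decreases by at most $5m$ when we move from $y_+$ against its gradient. Taylor's formula yields
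$$
|\nabla\lambda_\pm(y_\pm)|\le6\,\eps_q^{-2}\sqrt m\le\eps_{q_2}/3 .
$$
Also $|\lambda_+(y_+)-\lambda_-(y_-)|\le7m\le\eps_{q_2}/3$. By (G4) with the exponents $(q_1,q_2)$, the pair $(y_-,y_+)$ cannot be $\eps_{q_1}$-separated on $\Lambda_0$.

It follows that for some $|k|\le2b$ the point $z=T^ky_+$ satisfies $\dist(z,y_-)\le N^C\eps_{q_1}<\eps_q^2/2$. A translate of the eigenvector of $\lambda_+(y_+)$ is supported in $[-3b,3b]$ and is an approximate eigenvector of $H(z)$, with error at most $\eps_v$. The eigenvector of $\lambda_-(z)$ has the same two properties. Hence $H_{[-4b,4b]}(z)$ has an eigenvalue within $\eps_v$ of $\lambda_+(y_+)\ge E+5m/2$, and an eigenvalue within $\eps_v$ of $\lambda_-(z)<E+m$. These two eigenvalues are distinct, and both lie in $[E-\eps_q,E+\eps_q]$. This contradicts \eqref{eq:simple}.
\end{proof}

\section{Proofs of Theorems~\ref{th:main} and~\ref{th:large}}\label{sec:proofs}

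\begin{proof}[Proof of Theorem~\ref{th:main}]
Almost surely $N_0<\infty$. By Lemma~\ref{lem:green}, $L$ is continuous and $(D)$ holds on every compact interval $I$ on which $L>0$.

\smallskip
(2). By Proposition~\ref{prop:gaps}, the gaps contained in $I$ have lengths bounded below. So there are finitely many of them. At most two further gaps meet $I$.

\smallskip
(3). Fix $s\in(\sigma,1)$. Let $N$ be large, $\eps=\eps_s$, $\Lambda=[-N,N]$ and $E\in I$. Let $\Pi(x)$ be the spectral projection of $H(x)$ onto $[E-\eps^2,E+\eps^2]$, and let $e_0$ be the unit vector at the site $0$. Suppose that $x$ is outside the set in (G5), and put $\varphi=G_\Lambda e_0$. Then $\|\varphi\|\le1/\eps$, and $(D)$ gives $\|(H(x)-E)\varphi-e_0\|\le\eps$. Hence $\|\Pi(x)e_0\|\le2\eps$. Integrating in $x$, we obtain
$$
\cN([E-\eps^2,E+\eps^2])=\int\|\Pi(x)e_0\|^2\,dx\le\eps^{1/15}+4\eps^2 .
$$
Since $\eps_s(N+1)/\eps_s(N)\to1$, this proves (3).

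\smallskip
(1). Fix an open interval $I_0$ with rational endpoints. It remains to show that the event $\mathcal A=\{L\equiv0\text{ on }I_0\}$ has probability zero. We use the following remark. On a level set of a $C^1$ function of one variable, the derivative vanishes except at countably many points. Suppose that a function of $V$ is $C^1$ in each of the variables $\xi_k,\xi'_k$. By Fubini's theorem, all its partial derivatives then vanish almost surely on any given level set.

Let $\chi$ run over a countable dense set of real functions in $C_c^\infty(I_0)$. Put $F(E')=\int\chi(E)\log|E'-E|\,dE$, which is a smooth function. By the Thouless formula, $\Phi(V)=\int F(H(x))(0,0)\,dx$ is constant on $\mathcal A$. The derivative of $\Phi$ in the direction of a trigonometric monomial $W$ is $\int W(x)\,F'(H(x))(0,0)\,dx$. So almost surely on $\mathcal A$ the continuous function $F'(H(x))(0,0)$ vanishes identically. In particular $\Psi(V)=F'(H(0))(0,0)$ vanishes.

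Now apply the remark to $\Psi$. Its derivative in the direction $W$ is $\sum_nc_nW(T^n0)$, where $c_n$ is the derivative with respect to the potential at the site $n$. We have $\sum_n|c_n|<\infty$. To see this, write $F'$ near the spectrum as a Fourier integral, and apply Duhamel's formula and the Cauchy--Schwarz inequality to $e^{itH}$. Thus, almost surely on $\mathcal A$, the finite measure with masses $c_n$ at the distinct points $T^n0$ has vanishing Fourier coefficients. Hence $c_0=0$.

Let $G(z)=(H(0)-z)^{-1}(0,0)$. Its derivative with respect to the potential at the site $0$ is $-G(z)^2$. Therefore
$$
\Psi=\lim_{y\downarrow0}\int\chi(E)\operatorname{Re}G(E+iy)\,dE,\qquad c_0=-\lim_{y\downarrow0}\int\chi(E)\operatorname{Re}\bigl(G(E+iy)^2\bigr)\,dE .
$$
Almost surely on $\mathcal A$, both limits vanish for all $\chi$. By the first identity and the reflection principle, $G$ extends analytically across $I_0$, with purely imaginary values on $I_0$. The second identity then gives $|G|^2=0$ on $I_0$. So $G\equiv0$, which is impossible. Hence $\IP(\mathcal A)=0$.
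\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:large}]
The first harmonics embed $\tor^d$ in $\IR^{2d}$. By Sard's theorem, applied to their coefficients, $V$ is almost surely a Morse function. Also $\max V$ is a convex function of these coefficients, hence differentiable almost everywhere. So the maximum is almost surely attained at only one point, and the same is true of the minimum. Fix such a $V$ and an integer $N_*$. In view of \eqref{eq:tight}, it suffices to show that $\Sigma$ is an interval whenever $N_0(V,\kappa)\le N_*$ and $\kappa$ is small in terms of $V$ and $N_*$. We may take $N_0=N_*$. By Lemma~\ref{lem:green}, condition $(D)$ then holds on an interval containing $\Sigma$ and the range of $V$, with constants independent of $\kappa$.

Fix $\sigma<u<v<1$. Let $N_1=\lfloor(\log\frac1{2\kappa})^{1/v}\rfloor$ and $y=\eps_\sigma(N_1)$. We claim that every $E\in[\min V+y,\max V-y]$ is attained at a point where $|\nabla V|\ge c(V)\sqrt y$. Near $\min V$ and $\max V$ this follows from nondegeneracy. Every intermediate level set separates the torus, which a finite set cannot do since $d\ge2$. So it contains a regular point, and the claim follows by compactness.

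Let $\Gamma$ be the segment of length $y$ centered at such a point, in the direction of the gradient. On $\Gamma$ the function $V$ takes the values $E\pm y^2$. The box $\{0\}$ has the single branch $V$, whose defect is at most $2\kappa\le\eps_v(N_1)$. This is a crossing of $E$ at scale $N_1$. By Proposition~\ref{prop:persist},
$$
[\min V+y,\max V-y]\subset\Sigma .
$$

Suppose now that there is a gap $(E_-,E_+)$ with $E_-\ge\max V-y$. The lower end of the spectrum is treated in the same way. Let $N=\lceil(\log(2/\kappa))^{A+1}\rceil$, with $A$ from Proposition~\ref{prop:gaps}. As $\kappa\to0$, we have $\kappa=o(y)$, and $y$ is smaller than any negative power of $N$. The set $\mathcal U=\{V\ge\max V-2y\}$ is connected and has diameter $O(\sqrt y)$. By \eqref{eq:dyn},
$$
V(T^nx)\le\max V-N^{-C}\qquad\text{for }x\in\mathcal U,\ 0<|n|\le3N .
$$
At these sites, a solution with energy at least $\max V-3y$ therefore satisfies
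$$
|\psi(n)|\le e^{-1}\max\bigl(|\psi(n-1)|,|\psi(n+1)|\bigr).
$$
Let $\lambda$ be the top branch of $[-N,N]$. On $\mathcal U$ it satisfies $|\lambda-V|\le2\kappa$ and has defect at most $2e^{-N}$. All other branches stay below $\max V-3y$ there.

Take $x$ and $\psi$ from \eqref{eq:bdd} for the energy $E_+$. The equation at the site $0$ gives $|V(x)-E_+|\le2\kappa$, so $x\in\mathcal U$. Then $|\psi(\pm(N+1))|\le e^{-N}$, and hence $|\lambda(x)-E_+|\le2e^{-N}$. On the boundary of $\mathcal U$ we have $\lambda<E_-$. If the gap were longer than $4e^{-N}$, then $\lambda$ would take the value of its midpoint somewhere on $\mathcal U$. This is excluded by the bound on the defect. So the gap has length at most $4e^{-N}$, which contradicts Proposition~\ref{prop:gaps} for small $\kappa$. Thus $\Sigma$ has no gaps.
\end{proof}

\begin{thebibliography}{ComGerKlex}

\bibitem[Avi]{Avi} Avila, A. {\em Global theory of one-frequency Schr\"odinger operators.} Acta Math.\ 215 (2015), 1--54.

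\bibitem[AviBocDam]{AviBocDam} Avila, A., Bochi, J., Damanik, D. {\em Cantor spectrum for Schr\"odinger operators with potentials arising from generalized skew-shifts.} Duke Math.\ J.\ 146 (2009), 253--280.

\bibitem[BelHisSto]{BelHisSto} Bellissard, J., Hislop, P., Stolz, G. {\em Correlation estimates in the Anderson model.} J.\ Stat.\ Phys.\ 129 (2007), 649--662.

\bibitem[BouGolSch]{BouGolSch} Bourgain, J., Goldstein, M., Schlag, W. {\em Anderson localization for Schr\"odinger operators on $\IZ$ with potentials given by the skew-shift.} Comm.\ Math.\ Phys.\ 220 (2001), 583--621.

\bibitem[Cha]{Cha} Chan, J. {\em Method of variations of potential of quasi-periodic Schr\"odinger equations.} Geom.\ Funct.\ Anal.\ 17 (2008), 1416--1478.

\bibitem[Chu]{Chu} Chulaevsky, V. {\em Anderson localization for generic deterministic operators.} J.\ Funct.\ Anal.\ 262 (2012), 1230--1250.

\bibitem[ChuSin]{ChuSin} Chulaevsky, V., Sinai, Ya.\ G. {\em Anderson localization for the 1-D discrete Schr\"odinger operator with two-frequency potential.} Comm.\ Math.\ Phys.\ 125 (1989), 91--112.

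\bibitem[ChuSod]{ChuSod} Chulaevsky, V., Sodin, S. {\em Anderson localisation in stationary ensembles of quasiperiodic operators.} Preprint, 2021.

\bibitem[ComGerKle]{ComGerKle} Combes, J.-M., Germinet, F., Klein, A. {\em Generalized eigenvalue-counting estimates for the Anderson model.} J.\ Stat.\ Phys.\ 135 (2009), 201--216.

\bibitem[DamFil]{DamFil} Damanik, D., Fillman, J. {\em One-dimensional ergodic Schr\"odinger operators, I. General theory.} Graduate Studies in Mathematics 221, AMS, 2022.

\bibitem[GeJitYou]{GeJitYou} Ge, L., Jitomirskaya, S., You, J. {\em The supercritical Ten Martini Problem.} arXiv:2611.13068.

\bibitem[GolSch1]{GolSch1} Goldstein, M., Schlag, W. {\em H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions.} Ann.\ of Math.\ (2) 154 (2001), 155--203.

\bibitem[GolSch2]{GolSch2} Goldstein, M., Schlag, W. {\em On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations.} Ann.\ of Math.\ (2) 173 (2011), 337--475.

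\bibitem[GolSchVod]{GolSchVod} Goldstein, M., Schlag, W., Voda, M. {\em On the spectrum of multi-frequency quasiperiodic Schr\"odinger operators with large coupling.} Invent.\ Math.\ 217 (2019), 603--701.

\bibitem[GraVag]{GraVag} Graf, G.\ M., Vaghi, A. {\em A remark on the estimate of a determinant by Minami.} Lett.\ Math.\ Phys.\ 79 (2007), 17--22.

\bibitem[HanSchYan]{HanSchYan} Han, R., Schlag, W., Yang, F. {\em Cantor spectrum at a fixed Diophantine frequency.} arXiv:2611.31904.

\bibitem[HunSauYor]{HunSauYor} Hunt, B., Sauer, T., Yorke, J. {\em Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces.} Bull.\ Amer.\ Math.\ Soc.\ 27 (1992), 217--238.

\bibitem[Joh]{Joh} Johnson, R. {\em Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients.} J.\ Differential Equations 61 (1986), 54--78.

\bibitem[Kr\"u]{Kru} Kr\"uger, H. {\em The spectrum of skew-shift Schr\"odinger operators contains intervals.} J.\ Funct.\ Anal.\ 262 (2012), 773--810.

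\bibitem[KuiNie]{KuiNie} Kuipers, L., Niederreiter, H. {\em Uniform distribution of sequences.} Wiley, 1974.

\bibitem[Min]{Min} Minami, N. {\em Local fluctuation of the spectrum of a multidimensional Anderson tight binding model.} Comm.\ Math.\ Phys.\ 177 (1996), 709--725.

\bibitem[Mon]{Mon} Montgomery, H.\ L. {\em Ten lectures on the interface between analytic number theory and harmonic analysis.} CBMS 84, AMS, 1994.

\bibitem[Pia]{Pia} Piao, D. {\em On the genericity of the spectrum intervalization for multi-frequency quasiperiodic Schr\"odinger operators.} arXiv:2602.07445.

\bibitem[Sin]{Sin} Sinai, Ya.\ G. {\em Anderson localization for one-dimensional difference Schr\"odinger operator with quasi-periodic potential.} J.\ Stat.\ Phys.\ 46 (1987), 861--909.

\end{thebibliography}
\end{document}
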